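\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{qu}[tm]{Question}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\End}{\mathcal{E}nd_0}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\vM}{\check{M}}
\newcommand{\vN}{\check{N}}
\newcommand{\vB}{\check{B}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}

\title{A Beauville decomposition for the Chow ring\\ of the moduli space of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the rational Chow ring of the moduli space of stable Higgs bundles, of any coprime rank and degree on any complex curve of genus at least two, carries a multiplicative grading which extends Beauville's grading on the smooth fibres of the Hitchin map and lifts the splitting of the perverse filtration given by $P=W$. The projectors are given by algebraic cycles on the fibre square of the Hitchin map. We also prove a hard Lefschetz theorem for this grading, modulo rational equivalence.
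\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The main result}

The rational Chow ring of an abelian variety has a second grading besides codimension. By a theorem of Beauville \cite{beau}, it is the direct sum of the subspaces on which multiplication by $m$ acts, by pull-back, as $m^w$. On the total space of an abelian fibration with singular fibres there is no multiplication by $m$. What remains of the grading in cohomology is the perverse filtration, and Bae, Maulik, Shen and Yin \cite{bmsy} have shown that this filtration need not have a multiplicative splitting. Lagrangian fibrations are expected to behave better: Maulik, Shen and Yin predict a multiplicative splitting which holds modulo rational equivalence. See \cite[Conjecture 3.11]{msy3} and the motivic version discussed after it.

The basic noncompact example is the Hitchin map $h:M\to B$, where $M$ is the moduli space of stable Higgs bundles of coprime rank and degree on a curve $C$. The identity $P=W$, conjectured in \cite{dchm} and proved in \cite{ms,hmms}, identifies the perverse filtration with the weight filtration of the character variety. The latter has a canonical multiplicative splitting $H^*(M,\Q)=\bigoplus_w H_{(w)}$. This splitting comes from a different algebraic structure on the same manifold, so that it says nothing about algebraic cycles on $M$.

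In this paper we construct the predicted splitting of the Chow ring of $M$. Let $2N=\dim M$. Theorem \ref{main} gives, for every smooth variety $Y$, a decomposition
\[
\CH^*(M\times Y)=\bigoplus_{w=0}^{2N}\CH^*_{(w)}(M\times Y),\qquad
\CH^*_{(w)}\cdot \CH^*_{(w')}\subseteq \CH^*_{(w+w')},
\]
whose projectors are given by cycles on $M\times_BM$ independent of $Y$. It restricts to Beauville's decomposition on the Jacobians of the smooth spectral curves, and it induces $\bigoplus_wH_{(w)}$ in cohomology. Concretely, give weight $k$ to the $k$-th component of the normalized Chern character of the universal bundle. Then every homogeneous part of a tautological relation modulo rational equivalence is again a relation. Theorem \ref{hl} states that a divisor class of weight two satisfies hard Lefschetz for this grading, on Chow groups.

Statements of this kind are not formal consequences of their cohomological versions, even for motives built from a curve. For instance, the grading of $H^*(C,\Q)$ by degree has no multiplicative motivic lift if $C$ is very general of genus at least three; see \cite{flv}.

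The closest earlier results are the following. Deninger and Murre \cite{dm} and K\"unnemann \cite{ku} proved the analogues of our two theorems for abelian schemes. Negu\c{t}, Oberdieck and Yin \cite{noy} constructed multiplicative gradings on the Chow rings of Hilbert schemes of K3 surfaces. Maulik, Shen and Yin proved that the motivic perverse \emph{filtration} is multiplicative for compactified Jacobian fibrations of integral locally planar curves \cite{msy1}. They also lifted the decomposition theorem for $h$ to Chow motives \cite{msy2}, without a multiplicative splitting. In cohomology, an $\mathfrak{sl}_2$-triple which splits the perverse filtration of $h$ was built from Hecke operators by Hausel, Mellit, Minets and Schiffmann \cite{hmms}.

In the proof we allow the Higgs field a simple pole at a point $x$ which \emph{moves} on $C$. When the residue is generic, the root lattice acts on the resulting moduli space by automorphisms, through Hecke modifications at $x$. We multiply a relation by the Vandermonde class, apply an element $\mu$ of the lattice, and specialize the residue to zero. The outcome is polynomial in $\mu$. After integration over $x\in C$, its linear part gives the grading operator and its quadratic part gives the dual Lefschetz operator.

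Several ingredients are borrowed. The lattice action at a moving point is that of Yun's global Springer theory \cite{yun}. Generic residues and the passage from parabolic to ordinary Higgs bundles are used in \cite{hmms}, and specialization of cycles is used in \cite{riess,msy2}. The generation of the Chow ring by tautological classes is proved by Markman's method \cite{mark}. Our formula for the dual Lefschetz operator is a higher rank analogue of Polishchuk's differential operator for Jacobians \cite{pol}.

The prediction in \cite{msy3} also has a relative form, in which multiplicativity is an identity of cycles on $M\times_BM\times_BM$. We do not prove this stronger form; see \S\ref{question}.

\subsection{Notation}

We work over the complex numbers. Chow groups and cohomology groups have rational coefficients, and we use the intersection theory of \cite{fulton}. We fix a smooth connected projective curve $C$ of genus $g\geq2$, with canonical bundle $K_C$ and Jacobian $J$, and coprime integers $n\geq 2$ and $d$. The letter $Y$ always denotes a smooth quasi-projective variety. Pull-backs along projections are omitted, and $\int_Z$ is the push-forward along a projective factor $Z$.

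Let $A$ be an abelian variety of dimension $a$. By \cite{beau,dm}, there are cycles $\pi^A_j$ on $A\times A$, $0\leq j\leq 2a$, which decompose $\CH^*(A\times Y)$, for every $Y$, into the subspaces on which $[m]^*=m^j$ for all $m$. We say that these classes have \emph{weight} $j$. This grading is multiplicative. By \cite{ku}, multiplication by a symmetric ample class is the raising operator of an $\mathfrak{sl}_2$-triple of correspondences on $A$ whose semisimple element acts as $j-a$ in weight $j$.

For a vector bundle $E$ of rank $n$, we set
\[
P(E)=\sum_{k\geq0}P_k(E):=\ch(E)\,\exp(-c_1(E)/n).
\]
Here $P_k$ has codimension $k$, $P_0=n$ and $P_1=0$. The class $P(E)$ does not change when $E$ is tensored with a line bundle.

\section{The moduli space of Higgs bundles and its tautological classes}

\subsection{The spaces $M$ and $\vM$}

We refer to \cite{nit,simpson,bnr} for the following facts. The moduli space $M$ of stable pairs $(E,\varphi:E\to E\otimes K_C)$ of rank $n$ and degree $d$ is smooth, connected and quasi-projective, and it carries a universal family. The Hitchin map $h:M\to B$, given by the characteristic polynomial of $\varphi$, is proper.

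Fix a line bundle $\delta$ of degree $d$ on $C$. Let $\vM\subset M$ be the smooth subvariety where $\det E\simeq\delta$ and $\mathrm{tr}\,\varphi=0$, and let $\vM\to\vB$ be its Hitchin map. We have $\dim M=2N$ and $\dim\vM=2\vN$, where
\[
\vN=(n^2-1)(g-1),\qquad N=\vN+g.
\]
The map
\[
q:\vM\times J\times H^0(K_C)\longrightarrow M,\qquad
((E,\varphi),L,\omega)\longmapsto(E\otimes L,\varphi+\omega),
\]
is an \'etale Galois cover with group $J[n]$, and it lies over an isomorphism $\vB\times H^0(K_C)\simeq B$. By homotopy invariance we obtain a ring isomorphism
\begin{equation}\label{cover}
q^*:\CH^*(M\times Y)\stackrel{\simeq}{\longrightarrow}\CH^*(\vM\times J\times Y)^{J[n]}.
\end{equation}

\subsection{The tautological ring $T(Y)$}\label{taut}

Let $P=P(E)\in\CH^*(\vM\times C)$, where $E$ is a universal bundle. A \emph{symbol} is a pair $(\mathbf{k};z)$, where $\mathbf{k}=(k_1,\ldots,k_m)$, $m\geq0$, is a sequence of integers $k_a\geq2$, and $z\in\CH^*(C^m\times Y)$. Its \emph{weight} is $|\mathbf{k}|=\sum k_a$, and its value is
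\begin{equation}\label{symbol}
\langle\mathbf{k};z\rangle:=\int_{C^m}P_{k_1}^{(1)}\cdots P_{k_m}^{(m)}\cdot z\ \in\ \CH^*(\vM\times Y).
\end{equation}
The superscript $(a)$ indicates that the $a$-th factor of $C^m$ is used.

An \emph{expression} $R$ is a finite formal sum of symbols. If $Z$ is smooth and $Q=\sum Q_k\in\CH^*(Z\times C)$, we define $R(Q)\in\CH^*(Z\times Y)$ by putting $Q$ in place of $P$ in (\ref{symbol}). This operation commutes with pull-backs in $Z$.

Let $T_w(Y)$ be the span of the values of the symbols of weight $w$, and let
\[
T(Y):=\sum_{w\geq0}T_w(Y)\subseteq\CH^*(\vM\times Y).
\]
Concatenation of symbols shows that
\begin{equation}\label{mult}
T_w(Y)\cdot T_{w'}(Y)\subseteq T_{w+w'}(Y).
\end{equation}
Our main task is to show that the sum defining $T(Y)$ is direct.

We record two simple facts. First, since $z$ may contain classes of diagonals, we may allow in (\ref{symbol}) any number of factors $P_k$ on each copy of $C$; the weight is still the sum of all the indices. Second, if $Z$ is smooth and projective, then $\int_Z$ and the correspondences on $Z$ act on a class $\langle\mathbf{k};z\rangle\in T(Z\times Y)$ through their action on $z$.

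\subsection{The equality $q^*\CH^*(M\times Y)=T(J\times Y)$}

The following is the Chow version of Markman's generation theorem, and we follow his proof \cite{mark}. For K3 surfaces, Marian and Zhao \cite{mz} observed that his formula for the diagonal holds modulo rational equivalence.

\begin{pr}\label{gen}
For every $Y$, the image of {\rm(\ref{cover})} is $T(J\times Y)$.
\end{pr}
{\em Proof.} The class $P$ is invariant under $J[n]$. Translations by $J[n]$ act trivially on $\CH^*(J\times C^m\times Y)$, because $[n]^*$ is bijective. Hence $T(J\times Y)$ is contained in the image.

For the converse, let $\rho:\Sigma\to C$ be the ruled surface which compactifies the total space of $K_C$, and let $\Sigma_\infty$ be the section at infinity. A Higgs bundle $(E,\varphi)$ corresponds to a pure one-dimensional sheaf $\mathcal{F}$ whose support misses $\Sigma_\infty$, through the exact sequence
\begin{equation}\label{bnr}
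0\longrightarrow\rho^*(E\otimes K_C^{-1})(-\Sigma_\infty)\longrightarrow\rho^*E\longrightarrow\mathcal{F}\longrightarrow0.
\end{equation}
The integer $\chi=d+n(1-g)$ is prime to $n$. Polarize $\Sigma$ by $\Sigma_\infty+a\,\rho^*(\mathrm{pt})$, with $a$ large and prime to $\chi$. Then $\mathcal{F}$ has Hilbert polynomial $an\,t+\chi$, and the two notions of stability agree. Since $\gcd(an,\chi)=1$, the stable sheaves with this Hilbert polynomial have a fine projective moduli space \cite[Chapter 4]{hl}, which contains $M$ as an open subset. Let $\widetilde{M}$ be a projective resolution of the closure of $M$, isomorphic over $M$. Let $\mathcal{G}$ be the induced family on $\widetilde{M}\times\Sigma$, and let $\Gamma\subset M\times\widetilde{M}$ be the graph of the inclusion.

The relative $R\mathrm{Hom}(\mathcal{G},\mathcal{F})$ is represented on $M\times\widetilde{M}$ by a complex of vector bundles $U_0\to U_1\to U_2$. The class $U=U_1-U_0-U_2$ has rank $n^2(2g-2)=2N-2$. The canonical bundle of $\Sigma$ is trivial away from $\Sigma_\infty$. By stability and Serre duality, the fibrewise groups $\mathrm{Hom}$ and $\mathrm{Ext}^2$ therefore vanish off $\Gamma$. On the complement of $\Gamma$, the class $U$ is thus the class of a vector bundle of rank $2N-2$. As $\Gamma$ is irreducible of codimension $2N$, the localization sequence gives
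\[
c_{2N-1}(U)=0,\qquad c_{2N}(U)=\lambda[\Gamma]\quad\mbox{for some }\lambda\in\Q.
\]
Markman proves that $c_{2N}(U)=[\Gamma]$ in cohomology. This is \cite[Lemma 4]{mark}, which applies to any three-term complex of rank $2N-2$ such that the cokernels of $U_1\to U_2$ and $U_1^\vee\to U_0^\vee$ are line bundles on a smooth subvariety of codimension $2N$. Here the two cokernels are relative $\mathrm{Ext}^2$ sheaves of universal families, which are line bundles on $\Gamma$, as in \emph{loc.\ cit.} The cohomology class of $\Gamma$ is nonzero, since it restricts to the class of a point on $\{\mathrm{pt}\}\times\widetilde{M}$. Hence $\lambda=1$.

By (\ref{bnr}) and Grothendieck--Riemann--Roch, $\ch(U)=\int_C\ch(E)\cdot z$ for some $z\in\CH^*(C\times\widetilde{M})$, where $E$ is now universal on $M\times C$. If $\mathcal{P}$ is a Poincar\'e bundle on $J\times C$, then
\[
q^*\ch(E)=P\cdot\exp\big(c_1(\mathcal{P})+c_1(\delta)/n\big)\cdot e^{\ell}
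\]
for some $\ell\in\CH^1(\vM\times J)$. Hence $q^*\ch(U)\,e^{-\ell}\in T(J\times\widetilde{M})$. In rank $2N-2$, multiplying the Chern character by $e^{-\ell}$ changes $c_{2N}$ into $c_{2N}+\ell\,c_{2N-1}$. Since $c_{2N-1}(U)=0$, the class $q^*[\Gamma]$ is a polynomial in the components of $q^*\ch(U)\,e^{-\ell}$, and so it lies in $T(J\times\widetilde{M})$.

Finally, every $\xi\in\CH^*(M\times Y)$ extends to a class $\widetilde{\xi}$ on $\widetilde{M}\times Y$, and
\[
q^*\xi=\int_{\widetilde{M}}q^*[\Gamma]\cdot\widetilde{\xi}\ \in\ T(J\times Y).
\]
\qed

\section{Hecke modifications at a moving pole and the operators $\D$ and $\F$}

\subsection{The family $\cN\to C\times\A^1$}

Let $\cH\to C$ be the relative moduli space of triples $(x,E,\varphi)$, where $x\in C$, the bundle $E$ has rank $n$ and determinant $\delta$, the field $\varphi:E\to E\otimes K_C(x)$ is traceless, and $(E,\varphi)$ is stable. It is quasi-projective and it carries a universal family. Its Hitchin map to the vector bundle $\cB\to C$ with fibres $\bigoplus_{i=2}^nH^0(K_C(x)^{\otimes i})$ is proper \cite{nit,simpson}. Note that $\vB\times C$ is a subbundle of $\cB$.

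Fix distinct complex numbers $\tau_1,\ldots,\tau_n$ with sum zero, such that no nonempty proper subset of them has sum zero. Let $\cN$ parametrize the following data:
\begin{enumerate}
\item a point $(x,E,\varphi)\in\cH$ and a scalar $t\in\A^1$;
\item a complete flag in $E_x$, preserved by $\Res_x\varphi$, such that $\Res_x\varphi$ acts as $t\tau_i$ on the $i$-th graded piece $L_i$.
\end{enumerate}
We number the pieces so that $L_1$ is a subspace of $E_x$. The map $\cN\to\cB\times\A^1$ is proper. We write $\cN_0$ for the fibre over $t=0$, $\cN^\circ$ for its complement, and $i:\Phi\to\cN_0$ for the locus where the residue vanishes. Thus $\Phi$ is the bundle of complete flags of the universal bundle on $\vM\times C$. Let $p:\Phi\to\vM$ be the projection.

We use the following classes on $\cN$:
\[
K:=x^*c_1(K_C),\qquad y_i:=c_1(L_i)-\frac1n\,c_1(E_x),\qquad V:=\prod_{i<j}(y_i-y_j).
\]
We write $P$ also for $P(E)\in\CH^*(\cN\times C)$, and $\Delta\subset\cN\times C$ for the graph of $x$ and for its class. We have
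\begin{equation}\label{roots}
K^2=0,\qquad\sum_iy_i=0,\qquad P_k|_\Delta=\frac1{k!}\sum_iy_i^k.
\end{equation}

\begin{lm}\label{smooth}
The map $\cN\to C\times\A^1$ is smooth, and $[\Phi]=V$ in $\CH^*(\cN_0)$. Moreover, with $c:=(-1)^{n(n-1)/2}\,n!$, we have
\begin{equation}\label{push}
\frac1c\,p_*(V\cdot b)=\int_Cb\qquad\mbox{for all }b\in\CH^*(\vM\times C\times Y).
\end{equation}
\end{lm}
{\em Proof.} We first show that $(x,\Res):\cH\to C\times[\mathfrak{sl}_n/\mathrm{PGL}_n]$ is smooth. Take a deformation of $(x,E,\varphi)$ over an Artin ring and trivialize $E$ along $x$. Prescribe liftings of $x$ and of the matrix $\Res_x\varphi$ to a small extension. The pair $(E,\varphi)$ lifts locally on $C$ with these data, and the obstruction to a global lifting lies in
\[
\mathbb{H}^2\big(C,\ \End(E)(-x)\xrightarrow{[\varphi,-]}\End(E)\otimes K_C\big).
\]
This group is Serre dual to the space of traceless endomorphisms of $E$ which commute with $\varphi$. It vanishes by stability.

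Let $\mathfrak{n}$ be the space of strictly upper triangular matrices and let $G_+\subset\mathrm{PGL}_n$ be the upper triangular Borel subgroup. The space $\cN$ is the base change of $\cH$ along
\[
\big[\{(t,a):a\in t\,\mathrm{diag}(\tau)+\mathfrak{n}\}/G_+\big]\longrightarrow[\mathfrak{sl}_n/\mathrm{PGL}_n].
\]
It follows that $\cN\to C\times\A^1$ is smooth. It also follows that, on $\cN_0$, the residue is a transverse section of the vector bundle associated with $\mathfrak{n}$. This bundle has Chern roots $y_i-y_j$, $i<j$, so $[\Phi]=V$. Its restriction to $\Phi$ is the relative cotangent bundle of $\Phi\to\vM\times C$, whose top Chern class has degree $c$ on the fibres. This gives (\ref{push}).
\qed

\subsection{The action of the root lattice on $\cN^\circ$}

Let $\Lambda=\{\mu\in\Z^n:\sum\mu_i=0\}$. For $\mu\in\Lambda$ we define classes on all of $\cN$ and $\cN\times C$ by
\begin{equation}\label{shift}
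V^\mu:=V+K\sum_i\mu_i\frac{\partial V}{\partial y_i},\qquad
P^\mu:=P-\Delta\sum_ie^{y_i}\Big(\mu_i+\frac12\mu_i^2K\Big).
\end{equation}

\begin{lm}\label{hecke}
For every $\mu\in\Lambda$ there is an automorphism $X_\mu$ of $\cN^\circ$ over $\cB\times\A^1$ such that $X_\mu^*V=V^\mu$ and $X_\mu^*P=P^\mu$.
\end{lm}
{\em Proof.} Over $\cN^\circ$ the residue has distinct eigenvalues, so it determines the flag. By Hensel's lemma, on the formal neighbourhood of $\Delta$ the universal pair $(E,\varphi)$ is canonically a direct sum of pairs of rank one, $E=\bigoplus E_i$, with $E_i|_\Delta=L_i$. Let $E^\mu$ be the bundle which is equal to $E$ off $\Delta$ and to $\bigoplus E_i(-\mu_i\Delta)$ along $\Delta$. It has the same determinant as $E$. The field $\varphi$ maps $E^\mu$ to $E^\mu\otimes K_C(\Delta)$ and has the same characteristic polynomial. The eigenline of the new residue for the eigenvalue $t\tau_i$ is $L_i\otimes x^*K_C^{\otimes\mu_i}$.

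The new pairs are stable because they have no nonzero proper invariant subbundle. Indeed, the trace of $\varphi$ on such a subbundle would be a differential with a single pole, whose residue is $t$ times a proper partial sum of the $\tau_i$. This contradicts the residue theorem. We thus obtain a morphism $X_\mu:\cN^\circ\to\cN^\circ$ with inverse $X_{-\mu}$, and $X_\mu^*E$ is $E^\mu$ up to a line bundle on $\cN^\circ$.

We have $X_\mu^*y_i=y_i+\mu_iK$, which gives $X_\mu^*V=V^\mu$ since $K^2=0$. Replacing $E_i(-j\Delta)$ by $E_i(-(j+1)\Delta)$ subtracts from the Chern character the class
\[
\Delta\cdot e^{c_1(L_i)+jK}\Big(1+\frac12K\Big)=\Delta\cdot e^{c_1(L_i)}\Big(1+\Big(j+\frac12\Big)K\Big).
\]
The last factor is the increment of $\mu_i+\frac12\mu_i^2K$ from $\mu_i=j$ to $\mu_i=j+1$. As $c_1(E^\mu)=c_1(E)$, we get $X_\mu^*P=P^\mu$.
\qed

\subsection{Specialization to $t=0$}

The automorphism $X_\mu$ need not extend to $\cN_0$, but it has a limit as a correspondence.

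\begin{lm}\label{spec}
For every $\mu\in\Lambda$ there is a cycle class $Z_\mu$ on $\cN_0\times_{\cB}\cN_0$, of dimension $\dim\cN_0$, with the following property. If $a,b\in\CH^*(\cN\times Y)$ satisfy $X_\mu^*a=b$ on $\cN^\circ\times Y$, then
\[
(Z_\mu)_*(a|_{\cN_0\times Y})=b|_{\cN_0\times Y}.
\]
\end{lm}
{\em Proof.} Let $Z$ be the closure of $\{(s,X_\mu s):s\in\cN^\circ\}$ in $\cN\times_{\cB\times\A^1}\cN$. The projections $p_1,p_2:Z\to\cN$ are proper. Let $Z_\mu$ be the Gysin restriction of $[Z]$ to $t=0$, acting from the second factor to the first. Since $\cN\times Y$ is smooth, we can form
\[
b':=p_{1*}\big(p_2^*a\cap[Z\times Y]\big)\in\CH^*(\cN\times Y).
\]
Gysin restriction to $t=0$ commutes with both operations in this formula, so $b'$ restricts on $\cN_0\times Y$ to $(Z_\mu)_*(a|_{\cN_0\times Y})$. On $\cN^\circ\times Y$ we have $b'=b$. Hence $b'-b$ is pushed forward from the principal divisor $\cN_0\times Y$, and its restriction to this divisor is zero.
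\qed

We define
\[
S_\mu:=i^*\circ(Z_\mu)_*\circ i_*\circ p^*:\ \CH^*(\vM\times Y)\longrightarrow\CH^*(\Phi\times Y).
\]

\begin{pr}\label{key}
Let $R$ be an expression, with value $r=R(P)\in T(Y)$. For every $\mu\in\Lambda$ we have
\[
S_\mu(r)=V^\mu\cdot R(P^\mu)\quad\mbox{in }\CH^*(\Phi\times Y).
\]
In particular, the right-hand side depends only on $r$, and not on $R$.
\end{pr}
{\em Proof.} The class $R(P)$ formed on $\cN\times Y$ restricts to $p^*r$ on $\Phi\times Y$. By Lemma \ref{smooth} and the projection formula, $i_*p^*r$ is the restriction to $\cN_0\times Y$ of $a:=V\cdot R(P)$. By Lemma \ref{hecke}, $X_\mu^*a=V^\mu\cdot R(P^\mu)$ on $\cN^\circ\times Y$. Apply Lemma \ref{spec} and restrict to $\Phi\times Y$.
\qed

\subsection{The linear and the quadratic term in $\mu$}

By (\ref{shift}), for $k\geq2$ we have
\begin{equation}\label{shiftk}
P_k^\mu=P_k-\Delta\,\ell_k(\mu)-\frac12\,\Delta\,K\sum_i\mu_i^2\frac{y_i^{k-2}}{(k-2)!},\qquad
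\ell_k(\mu):=\sum_i\mu_i\frac{y_i^{k-1}}{(k-1)!}.
\end{equation}
Proposition \ref{key} shows that, for $r\in T(Y)$, the map $\mu\mapsto S_\mu(r)$ is a polynomial function on $\Lambda$. Its degree is at most $w+1$ if $r\in T_w(Y)$. A polynomial function on a lattice determines its coefficients. Its linear part $A_1(r;\mu)$ and its quadratic part $A_2(r;\mu)$ are therefore well-defined forms on $\Lambda\otimes\Q$, with values in $\CH^*(\Phi\times Y)$, which depend linearly on $r$.

\begin{pr}\label{euler}
There is a linear operator $\D$ on $T(Y)$ which acts on $T_w(Y)$ as multiplication by $w$. Consequently,
\[
T(Y)=\bigoplus_{w\geq0}T_w(Y).
\]
\end{pr}
{\em Proof.} Since $\sum y_i=0$, the vector $y=(y_1,\ldots,y_n)$ belongs to $\Lambda\otimes\CH^1(\Phi)$, and we may substitute it for $\mu$ in a linear form. Define
\begin{equation}\label{defD}
\D(r):=n(n-1)(g-1)\,r-\frac1c\,p_*A_1(r;y).
\end{equation}
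Let $r=\langle\mathbf{k};z\rangle$. By Proposition \ref{key} and (\ref{shiftk}),
\[
A_1(r;\mu)=K\Big(\sum_i\mu_i\frac{\partial V}{\partial y_i}\Big)\,r
-V\sum_a\int_{C^m}\Delta^{(a)}\,\ell_{k_a}(\mu)\prod_{b\neq a}P_{k_b}^{(b)}\cdot z.
\]
We have $\sum y_i\,\partial V/\partial y_i=\frac12n(n-1)V$. By (\ref{roots}), we also have $\Delta^{(a)}\ell_k(y)=k\,\Delta^{(a)}P_k^{(a)}$. Therefore
\[
A_1(r;y)=V\Big(\frac{n(n-1)}2\,K\,r-\sum_ak_a\int_{C^m}\Delta^{(a)}\prod_bP_{k_b}^{(b)}\cdot z\Big).
\]
The class in parentheses comes from $\vM\times C\times Y$, so (\ref{push}) applies. Integration over $x\in C$ turns $K$ into $2g-2$ and removes $\Delta^{(a)}$. We obtain $\D(r)=|\mathbf{k}|\,r$. The subspaces $T_w(Y)$ thus lie in distinct eigenspaces of $\D$.
\qed

To describe the quadratic term, we introduce, for $k,l\geq2$, the symmetric polynomials
\begin{align*}
u_k&:=\frac1{(k-1)!}\sum_{i<j}\frac{y_i^{k-1}-y_j^{k-1}}{y_i-y_j}+\frac{n-1}{2n}\sum_i\frac{y_i^{k-2}}{(k-2)!},\\
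v_{k,l}&:=\frac1{(k-1)!\,(l-1)!}\Big(\sum_iy_i^{k+l-2}-\frac1n\sum_iy_i^{k-1}\sum_jy_j^{l-1}\Big).
\end{align*}
By (\ref{roots}), we may view them as classes on $\vM\times C$. They are polynomials in $P_2,\ldots,P_n$, of weights $k-2$ and $k+l-2$ respectively. In particular,
\begin{equation}\label{uv}
u_2=\frac{n(n-1)}2+\frac{n-1}2=\frac{n^2-1}2,\qquad v_{k,2}=k\,P_k.
\end{equation}

\begin{pr}\label{lower}
There is a linear operator $\F$ on $T(Y)$ such that
\begin{equation}\label{defF}
\F\langle\mathbf{k};z\rangle=\int_{C^m}\Big(\sum_{a<b}\Delta_{ab}\,v_{k_a,k_b}^{(a)}\prod_{e\neq a,b}P_{k_e}^{(e)}
-\sum_ac_1(K_C)^{(a)}\,u_{k_a}^{(a)}\prod_{e\neq a}P_{k_e}^{(e)}\Big)\cdot z,
\end{equation}
where the $\Delta_{ab}\subset C^m$ are the diagonals. It maps $T_w(Y)$ to $T_{w-2}(Y)$.
\end{pr}
{\em Proof.} Let $\mathrm{tr}$ be the trace of quadratic forms on $\Lambda\otimes\Q$ for the standard scalar product. It replaces $\mu_i\mu_j$ by $1-\frac1n$ if $i=j$, and by $-\frac1n$ if $i\neq j$. Define
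\[
\F(r):=\frac1c\,p_*\,\mathrm{tr}\,A_2(r;\mu).
\]
For $r=\langle\mathbf{k};z\rangle$, Proposition \ref{key} and (\ref{shiftk}) give
\begin{align*}
A_2(r;\mu)={}&\sum_{a<b}\int_{C^m}\Delta^{(a)}\Delta^{(b)}\,V\,\ell_{k_a}(\mu)\,\ell_{k_b}(\mu)\prod_{e\neq a,b}P_{k_e}^{(e)}\cdot z\\
&-\sum_a\int_{C^m}\Delta^{(a)}K\Big[\ell_{k_a}(\mu)\sum_i\mu_i\frac{\partial V}{\partial y_i}
+\frac V2\sum_i\mu_i^2\frac{y_i^{k_a-2}}{(k_a-2)!}\Big]\prod_{e\neq a}P_{k_e}^{(e)}\cdot z.
\end{align*}
The trace of $\ell_k\ell_l$ is $v_{k,l}$. The polynomial identities
\[
\sum_i\frac{\partial V}{\partial y_i}=0,\qquad
\sum_iy_i^{k-1}\frac{\partial V}{\partial y_i}=V\sum_{i<j}\frac{y_i^{k-1}-y_j^{k-1}}{y_i-y_j}
\]
show that the trace of the square bracket is $Vu_{k_a}$. Now (\ref{push}) gives (\ref{defF}). Every term of (\ref{defF}) has weight $|\mathbf{k}|-2$, by the first fact recorded in \S\ref{taut}.
\qed

\subsection{The action of $\mathfrak{sl}_2$ on $T(Y)$}

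Let $\alpha:=-\int_CP_2\in\CH^1(\vM)$. It has weight two. We denote multiplication by $\alpha$ by the same letter.

\begin{pr}\label{sl2}
The operators $(\alpha,\ \D-\vN,\ \F)$ form an $\mathfrak{sl}_2$-triple on $T(Y)$, which is a sum of finite-dimensional representations. In particular, $T_w(Y)=0$ for $w>2\vN$.
\end{pr}
{\em Proof.} Multiplication by $-\alpha$ appends an index $2$ to $\mathbf{k}$. In (\ref{defF}) this creates two kinds of new terms. By (\ref{uv}), those which pair the new index with an old one add up to $|\mathbf{k}|\,\langle\mathbf{k};z\rangle$. The one which involves the new index alone is
\[
-(2g-2)\,u_2\,\langle\mathbf{k};z\rangle=-\vN\,\langle\mathbf{k};z\rangle.
\]
Hence $[\alpha,\F]=[\F,-\alpha]=\D-\vN$. The other two relations say that $\alpha$ raises and $\F$ lowers the weight by two.

The operator $\alpha$ is nilpotent for reasons of dimension. The operator $\F$ is locally nilpotent because there are no negative weights. It follows that $T(Y)$ is a sum of finite-dimensional representations. The eigenvalues of $\D-\vN$ are thus symmetric about zero. Since they are at least $-\vN$, they are at most $\vN$.
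\qed

\begin{pr}\label{support}
There are cycle classes $\check{\pi}_w$ of dimension $2\vN$ on $\vM\times_{\vB}\vM$ which act on $T(Y)$, for every $Y$, as the projectors onto the subspaces $T_w(Y)$.
\end{pr}
{\em Proof.} By Proposition \ref{sl2}, the degree of $\mu\mapsto S_\mu(r)$ is at most $2\vN+1$, for all $Y$ and all $r\in T(Y)$. By interpolation, there are rational numbers $c_j$, depending only on $\vN$, such that
\[
A_1(r;\mu)=\sum_{j=0}^{2\vN+1}c_j\,S_{j\mu}(r).
\]
If $\epsilon_1,\ldots,\epsilon_n$ is the standard basis of $\Z^n$, then $A_1(r;y)=\sum_{i<n}y_i\,A_1(r;\epsilon_i-\epsilon_n)$. By (\ref{defD}), $\D$ is thus a fixed linear combination of the identity and of operators $r\mapsto p_*(y_i\,S_\mu(r))$.

Each of these operators is given by a cycle, obtained as follows. Take the refined pull-back of $Z_\mu$ along $i\times i$, which is a class on $\Phi\times_{\cB}\Phi=\Phi\times_{\vB\times C}\Phi$. Multiply it by $y_i$ on the first factor, and push it forward to $\vM\times_{\vB}\vM$. The result has dimension $\dim\cN_0-n(n-1)-1=2\vN$.

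The classes of dimension $2\vN$ on $\vM\times_{\vB}\vM$ are closed under composition, because $\vM$ is smooth and is proper over $\vB$ \cite{ch}. The projectors are the polynomials $\prod_{j\neq w}(\D-j)/(w-j)$, where $j$ runs from $0$ to $2\vN$.
\qed

\section{The main result, hard Lefschetz, and a question}

\subsection{The grading of $\CH^*(M\times Y)$}\label{grading}

By \S\ref{taut}, the projectors $\pi_j^J$ preserve each $T_k(J\times Y)$. In view of Proposition \ref{gen}, we can define $\CH^*_{(w)}(M\times Y)$ by
\[
q^*\,\CH^*_{(w)}(M\times Y)=\bigoplus_{k+j=w}\pi_j^J\,T_k(J\times Y).
\]

We recall the cohomological counterpart. By \cite{mark}, $H^*(M,\Q)$ is generated by $H^1(J,\Q)$ and by the K\"unneth components of the classes $P_k$, $k\geq2$. Give weight $1$ to the former and weight $k$ to the latter, and let $H_{(w)}$ be the span of the monomials of weight $w$. Shende \cite{shende} proved that, on the character variety, $H_{(w)}$ consists of classes of Hodge type $(w,w)$. Hence the sum of the $H_{(w)}$ is direct and splits the weight filtration $\mathscr{W}$. By the $P=W$ theorem \cite{ms,hmms}, it also splits the perverse filtration $\mathscr{P}$ of $h$, indexed from $0$ to $2N$:
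\[
\mathscr{P}_k=\mathscr{W}_{2k}=\bigoplus_{w\leq k}H_{(w)}.
\]

\begin{tm}\label{main}
For every smooth quasi-projective variety $Y$ we have
\[
\CH^*(M\times Y)=\bigoplus_{w=0}^{2N}\CH^*_{(w)}(M\times Y).
\]
This decomposition has the following properties.
\begin{enumerate}
\item It is multiplicative: $\CH^*_{(w)}\cdot\CH^*_{(w')}\subseteq\CH^*_{(w+w')}$.
\item Its projectors are given by classes $\pi_w\in\CH_{2N}(M\times_BM)$ which do not depend on $Y$.
\item The class $\pi_w$ acts on $H^*(M,\Q)$ as the projector onto $H_{(w)}$.
\item If the spectral curve of $b\in B$ is smooth, then the fibre $M_b$ has an origin for which restriction maps $\CH^*_{(w)}(M\times Y)$ to the part of $\CH^*(M_b\times Y)$ where $[m]^*=m^w$.
\end{enumerate}
\end{tm}
{\em Proof.} The decomposition follows from Propositions \ref{gen} and \ref{euler}. The weights are at most $2\vN+2g=2N$ by Proposition \ref{sl2}.

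Property 1 follows from (\ref{mult}) and from the multiplicativity of the grading attached to $J$.

For property 2, take the class $\sum_{k+j=w}\check{\pi}_k\times\pi_j^J\times[\mathrm{diagonal\ of\ }H^0(K_C)]$, with $\check{\pi}_k$ as in Proposition \ref{support}. Push it forward by $q\times q$ and divide by $\deg q$.

For property 3, let $\Gamma\subset M\times\widetilde{M}$ be as in the proof of Proposition \ref{gen}. Decompose $[\Gamma]=\sum\Gamma_w$, where $\Gamma_w=\pi_w\circ\Gamma\in\CH^*_{(w)}(M\times\widetilde{M})$. The class $q^*\Gamma_w$ is a sum of classes $\langle\mathbf{k};z\rangle$ such that the cohomology class of $z$ lies in $H^{w-|\mathbf{k}|}(J)\otimes H^*(C^m\times\widetilde{M})$. Hence $\Gamma_w$ maps $H^*(\widetilde{M},\Q)$ into $H_{(w)}$. The correspondence $\Gamma$ acts as the restriction $H^*(\widetilde{M},\Q)\to H^*(M,\Q)$. This map is surjective, because the cohomology of the semiprojective variety $M$ is pure \cite[Corollary 1.3.2]{hrv}. It follows that $\sum\pi_w$ acts as the identity and that the image of $\pi_w$ lies in $H_{(w)}$. This proves the claim, since the sum of the $H_{(w)}$ is direct.

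For property 4, let $\nu:C'\to C$ be the spectral curve of the traceless part of $b$, and let $A$ be the corresponding fibre of $\vM\to\vB$. By \cite{bnr}, $A$ is a torsor under the Prym variety of $\nu$, and the universal bundle on $A\times C$ is $\nu_*\mathcal{L}$ for a universal line bundle $\mathcal{L}$ on $A\times C'$. For any origin of $A$, the map $q:A\times J\to M_b$ is an isogeny, if we take the image of the origin as the origin of $M_b$. It therefore suffices to find an origin of $A$ such that $[m]^*P_k=m^kP_k$ on $A\times C$.

Let $\varrho$ be the class of the ramification divisor of $\nu$, and set
\[
\xi:=c_1(\mathcal{L})-\frac12\varrho-\frac1n\nu^*c_1(E)\in\CH^1(A\times C').
\]
Grothendieck--Riemann--Roch gives $P=\nu_*e^\xi$. In particular, $\nu_*\xi=P_1=0$. For $a\in A$, the class $\xi|_{\{a\}\times C'}$ thus has norm zero. The Prym variety is a divisible group, so after translating $a$ we may assume that this class vanishes. We take this point as the origin.

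The classes $\xi|_{A\times\{s\}}$, $s\in C'$, are algebraically equivalent to one another, and their sum over a fibre of $\nu$ is zero. They therefore lie in $\mathrm{Pic}^0(A)\otimes\Q$, where $[m]^*=m$. The class $[m]^*\xi-m\xi$ is thus trivial on every $A\times\{s\}$ and on $\{0\}\times C'$. By the seesaw principle it is zero. Hence $[m]^*P_k=m^kP_k$.
\qed

\subsection{Hard Lefschetz modulo rational equivalence}

Let $\theta$ be a symmetric ample class on $J$, and let $\eta\in\CH^1_{(2)}(M)$ be the class such that $q^*\eta=\alpha+\theta$.

\begin{tm}\label{hl}
For every $Y$, every $p$ and every $0\leq j\leq N$, multiplication by $\eta^j$ is an isomorphism
\[
\eta^j:\CH^p_{(N-j)}(M\times Y)\stackrel{\simeq}{\longrightarrow}\CH^{p+j}_{(N+j)}(M\times Y).
\]
\end{tm}
{\em Proof.} Two $\mathfrak{sl}_2$-triples act on $T(J\times Y)$: the one of Proposition \ref{sl2}, and K\"unnemann's triple for $(J,\theta)$. The second acts on a symbol only through the factor $J$ of $z$, so by (\ref{defF}) it commutes with the first. Their sum is again a locally finite $\mathfrak{sl}_2$-triple. Its raising operator is $\alpha+\theta$, and its semisimple element acts as $w-N$ in total weight $w$. The statement now follows from the representation theory of $\mathfrak{sl}_2$, since each weight space is graded by codimension and $\eta$ has codimension one.
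\qed

This is the analogue for Chow groups of the curious hard Lefschetz theorem for character varieties, proved by Mellit \cite{mellit}.

\subsection{A question on the relative motive}\label{question}

In Theorem \ref{main}, the cycles $\pi_w$ live on $M\times_BM$, but the identities they satisfy are proved only for their action on the groups $\CH^*(M\times Y)$. The relative form of the prediction in \cite{msy3} asks for more.

\begin{qu}{\rm
Can the $\pi_w$ be chosen to be orthogonal idempotents in $\CH_{2N}(M\times_BM)$, with multiplicativity holding as an identity in $\CH_{2N}(M\times_BM\times_BM)$?}
\end{qu}

The correspondences $Z_\mu$ are defined over the Hitchin base. The step of our argument which is not relative is Proposition \ref{gen}. It expresses the diagonal through tautological classes on $M\times\widetilde{M}$, and we know no such expression on $M\times_BM$.

\end{document}
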